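\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\td}{\tilde d}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Cut}{Cut}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Integral sectional curvature and finiteness]{Integral sectional curvature and topological finiteness at the critical exponent}
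\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that closed $n$-manifolds with Ricci curvature and volume bounded below and diameter bounded above have only finitely many homeomorphism types, provided that the negative part of the sectional curvature is bounded in the scale invariant Lorentz space $L^{n/2,1}$. Their total Betti number grows at most linearly in the $L^{n/2}$-integral of this negative part. Neither smallness nor an upper curvature bound is assumed. In even dimensions $n\geq4$ both conclusions fail for every exponent below $n/2$. The finiteness theorem extends that of Grove, Petersen and Wu to a class in which topology can concentrate at arbitrarily small scales.

\bigskip
\noindent\textbf{Keywords.} finiteness theorem, Betti numbers, integral sectional curvature
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $n\geq3$, and let
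\[
\sigma(x):=\max\Big\{0,\,-\min_{\Pi\subset T_xM}\Sec(\Pi)\Big\}
\]
be the negative part of its sectional curvature. A pointwise bound on $\sigma$ restricts the topology of $M$. Gromov \cite{Gromov} bounded the Betti numbers in terms of $n$, $\sup\sigma$ and the diameter. If the volume is also bounded below, then only finitely many homotopy types occur by Grove and Petersen \cite{GP}, and for $n\geq 4$ only finitely many homeomorphism types by Grove, Petersen and Wu \cite{GPW}. Perelman \cite{Perelman} showed that all of this fails if only the Ricci curvature is bounded below.

Integral curvature bounds lie between these two situations, and two kinds of finiteness theorems are available for them. The first kind controls the whole curvature tensor at the scale invariant exponent. Anderson and Cheeger \cite{AC} obtained finitely many diffeomorphism types from bounds on $|\Ric|$, volume, diameter and $\int|\Rm|^{n/2}$. Jiang and Wei \cite{JW} removed the upper Ricci bound, and in dimension four Cheeger and Naber \cite{CN} removed the integral bound. The second kind controls only $\sigma$. Petersen, Shteingold and Wei \cite{PSW} extended the Grove--Petersen theorem to manifolds on which the sectional curvature below a given constant is small in $L^q$, $q>n-1$. For integral Ricci curvature, comparison theory works in the larger range $q>n/2$, see \cite{Gallot,PW}.

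This leaves the problem of whether a bound that is both one-sided and scale invariant, and not assumed to be small, controls the topology. Here we give a positive answer for noncollapsed manifolds with a lower Ricci bound.

\begin{definition}
For $n\geq3$ and $v,D>0$, let $\cM(n,v,D)$ be the class of closed connected Riemannian $n$-manifolds with
\[
\Ric\geq-(n-1),\qquad \vol M\geq v,\qquad \diam M\leq D.
\]
\end{definition}

We measure $\sigma$ by $\int_M\sigma^{n/2}$ and by the Lorentz norm
\[
\|\sigma\|_{n/2,1}:=\int_0^\infty\vol\{\sigma>t\}^{2/n}\,dt .
\]
Both are unchanged when the metric is rescaled. On $\cM(n,v,D)$ the Lorentz norm is controlled by every $L^q$-norm with $q>n/2$. Our main results are the following two theorems.

\begin{theorem}\label{main1}
Let $n\geq4$ and $v,D,\Lambda>0$. The manifolds in $\cM(n,v,D)$ with $\|\sigma\|_{n/2,1}\leq\Lambda$ have only finitely many homeomorphism types. For $n\geq5$ they have only finitely many diffeomorphism types.
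\end{theorem}

\begin{theorem}\label{main2}
Let $n\geq3$ and $v,D>0$. There is $C=C(n,v,D)$ such that for every $M\in\cM(n,v,D)$ and every field $\mathbb F$,
\[
\sum_{i=0}^n b_i(M;\mathbb F)\leq C\Big(1+\int_M\sigma^{n/2}\Big).
\]
\end{theorem}

The exponent cannot be lowered, as a variant of Perelman's construction shows.

\begin{proposition}\label{sharp}
Let $n\geq4$ be even. There are $v,D>0$ such that for all $k\in\mathbb N$, $0<q<n/2$ and $\eps>0$, some simply connected $M\in\cM(n,v,D)$ satisfies $\Ric\geq0$, $b_2(M)=k$ and $\int_M\sigma^q\leq\eps$.
\end{proposition}

Thus, for even $n\geq4$, a bound on $\|\sigma\|_q$ controls the Betti numbers on the classes $\cM(n,v,D)$ if and only if $q\geq n/2$. There are finitely many unimodular forms of each rank, so by Freedman's theorem \cite{Freedman} the same threshold $q\geq2$ decides homeomorphism finiteness for simply connected four-manifolds. We do not know whether $L^{n/2,1}$ can be replaced by $L^{n/2}$ in Theorem~\ref{main1} in general, cf.~Remark~\ref{rem:open}.

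The examples in Proposition~\ref{sharp} contain copies of $\mathbb{CP}^{n/2}$ minus a ball of arbitrarily small size, while $\|\sigma\|_{n/2,1}$ stays fixed. Hence the Riemannian distances in Theorem~\ref{main1} have no common contractibility function, which is the basis of \cite{GP,GPW}. Nor are the annuli around a small piece of topology close to flat cones, as they are in \cite{AC,JW}. Our central step is to construct a different distance.

\begin{proposition}\label{remetrize}
Let $n\geq3$ and $v,D,\Lambda>0$. There are numbers $N_k=N_k(n,v,D,\Lambda)$ such that every $M\in\cM(n,v,D)$ with $\|\sigma\|_{n/2,1}\leq\Lambda$ carries a distance $\hat d$, inducing its topology, with the following properties.
\begin{itemize}
\item[-] Every $\hat d$-ball of radius $t\leq1/8$ is contractible in the concentric ball of radius $8t$.
\item[-] For each $k\geq1$, $M$ is covered by $N_k$ sets of $\hat d$-diameter at most $2^{-k}$.
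\end{itemize}
\end{proposition}

Theorem~\ref{main1} then follows from a theorem of Ferry \cite{Ferry}. To obtain $\hat d$, we prove triangle comparison with an error on every ball where $\sigma$ is small on average. Iterating over all smaller scales removes the error and gives local contractibility. The exceptional balls, counted over all dyadic scales, number at most $C\int\sigma^{n/2}$. They are separated by annuli that may span arbitrarily many scales. We cover these by a bounded number of thin tubes around radial geodesics, and such tubes are small for $\hat d$.

Section~\ref{sec:prelim} collects the comparison estimates, and Section~\ref{sec:local} establishes local contractibility. In Section~\ref{sec:necks} we decompose the manifold and prove Theorem~\ref{main2}. Proposition~\ref{remetrize} and Theorem~\ref{main1} are proved in Section~\ref{sec:tubes}. The examples are constructed in Appendix~\ref{app}.

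\section{Preliminaries on integral sectional curvature}\label{sec:prelim}

Throughout, $M\in\cM(n,v,D)$, and $C,c>0$ denote constants that depend only on $n,v,D$ and may change from line to line. By the Bishop--Gromov inequality,
\begin{equation}\label{ahlfors}
C_0^{-1}r^n\leq\vol B_r(x)\leq C_0r^n,\qquad 0<r\leq10,
\end{equation}
and the upper bound holds for all $r$. Write $d_p=d(p,\cdot)$. For a Borel set $E$ and $s>0$ we have $\int_Ed_p^{2-n}\leq Cs^2+s^{2-n}\vol E$, hence $\int_Ed_p^{2-n}\leq C(\vol E)^{2/n}$. Writing $\sigma=\int_0^\infty 1_{\{\sigma>t\}}\,dt$, we get
\begin{equation}\label{lorentz}
\|\sigma\|_{n/2}+\sup_{p\in M}\int_M\sigma\,d_p^{2-n}\leq C\|\sigma\|_{n/2,1}.
\end{equation}
The Lorentz norm will only be used through \eqref{lorentz}.

A \emph{ray} from $p$ is a unit speed geodesic $\gamma_\theta(t)=\exp_p(t\theta)$, restricted to times before its cut point. In polar coordinates the volume element is $J(t,\theta)\sinh^{n-1}t\,dt\,d\theta$, where we set $J=0$ from the cut point on. The function $J$ takes values in $[0,1]$ and is nonincreasing in $t$. For rays $\gamma,\gamma'$ from $p$ we put
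\[
\Theta_{\gamma,\gamma'}(r):=\frac{d(\gamma(r),\gamma'(r))}{r}\in[0,2].
\]
Define $e_p(p)=0$, $e_p=\infty$ on $\Cut(p)$, and
\[
e_p(\gamma_\theta(r)):=\frac1r\int_0^rt^2\sigma(\gamma_\theta(t))\,dt,\qquad
\cF_p(y,z):=\inf_\zeta\int_\zeta e_p,
\]
where $\zeta$ runs through the unit speed minimizing geodesics from $y$ to $z$. This quantity is the error in triangle comparison.

\begin{lemma}\label{comparison}
(i) If $p,z\notin\Cut(y)$, then
\[
d(p,z)^2\leq|\exp_y^{-1}p-\exp_y^{-1}z|^2+2d(y,z)\cF_p(y,z).
\]
(ii) Let $\gamma,\gamma'$ be rays from $p$, let $0<\lambda\leq1$, and let $\ell(s)=d(\gamma(s),\gamma'(\lambda s))$. For almost every $s$ at which $\ell$ is defined,
\[
\Big(\frac{\ell(s)}s\Big)'\leq s^{-2}\cF_p(\gamma(s),\gamma'(\lambda s)).
\]
\end{lemma}

\begin{proof}
Insert the fields $(t/r)E(t)$, with $E$ parallel, into the index form. This gives $\Hess\frac12d_p^2\leq(1+e_p)g$ outside $\Cut(p)$. Let $\zeta\colon[0,\ell]\to M$ be a minimizing geodesic with $\int_\zeta e_p<\infty$, and let $h=\frac12d_p^2\circ\zeta$. Then $\zeta$ avoids $\Cut(p)$ at almost every time. Since $h$ is semiconcave, the singular part of $h''$ is nonpositive. Thus
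\[
h''\leq1+e_p\circ\zeta
\]
in the sense of distributions. Integrating twice proves (i).

For (ii), let $s$ be a point of differentiability. If $\ell(s)=0$, then $\ell'(s)=0$. Otherwise let $\zeta$ join $\gamma(s)$ to $\gamma'(\lambda s)$. The first variation formula gives
\[
s\ell'(s)=h'(\ell)-h'(0)\leq\ell+\int_\zeta e_p.\qedhere
\]
\end{proof}

To average the error we use the segment inequality of Cheeger and Colding \cite[Theorem~2.11]{CC}. Together with \eqref{ahlfors} it states that
\begin{equation}\label{segment}
\int_{B_s(x)}\int_{B_s(x)}\cF_p(y,z)\,dy\,dz\leq Cs^{n+1}\int_{B_{2s}(x)}e_p,\qquad 0<s\leq1.
\end{equation}
Moreover, $J(r,\theta)\leq J(t,\theta)$ for $t\leq r$ implies, for $s\leq10$,
\begin{equation}\label{ep}
\int_{B_s(p)}e_p\leq C\int\!\!\int_0^st^2\sigma(\gamma_\theta(t))J(t,\theta)\int_t^sr^{n-2}dr\,dt\,d\theta
\leq Cs^{n-1}\int_{B_s(p)}\sigma\,d_p^{3-n}.
\end{equation}

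We also need many long rays. The function $V_p(t):=\int J(t,\theta)\,d\theta$ is nonincreasing and bounded by $\vol S^{n-1}$. We call $[a,b]\subset(0,1/2]$ \emph{$\tau$-pinched} at $p$ if $V_p(a/2)-V_p(2b)\leq\tau$. To such an interval we attach the measure
\[
\mu:=J(2b,\theta)\,d\theta,
\]
which is concentrated on rays of length greater than $2b$.

\begin{lemma}\label{rays}
Let $0<\beta<1/10$, and let $[a,b]$ be $\tau$-pinched at $p$, where $\tau$ is sufficiently small in terms of $\beta,n,v,D$. If $r=d_p(y)\in[a,b]$, then the set
\[
E(y):=\{\theta:\ \gamma_\theta\text{ has length}>2b,\ d(\gamma_\theta(r),y)<\beta r\}
\]
satisfies $\mu(E(y))\geq c\beta^{n-1}$.
\end{lemma}

\begin{proof}
If $\gamma_\theta(t)\in B_{\beta r/2}(y)$, then $|t-r|<\beta r/2$. If in addition $\gamma_\theta$ has length greater than $2b$, then $\theta\in E(y)$. For these $t$ the measure $J(t,\theta)\,d\theta-\mu$ is nonnegative and has mass at most $\tau$. Therefore
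\[
c(\beta r)^n\leq\vol B_{\beta r/2}(y)\leq C\beta r^n\big(\mu(E(y))+\tau\big).\qedhere
\]
\end{proof}

\section{Local contractibility at scales of small curvature}\label{sec:local}

In this section we fill small spheres in regions where
\[
\cE(x,R):=R^{2-n}\int_{B_R(x)}\sigma
\]
is small at all small scales. The models form the class $\cY$ of complete Alexandrov spaces of nonnegative curvature \cite{BGP} that carry a measure satisfying \eqref{ahlfors} for all $r>0$. Its members have dimension $n$. The class is invariant under scaling and compact in the pointed Gromov--Hausdorff topology.

\begin{lemma}\label{approx}
For every $\eta>0$ there are $K(\eta)\geq1$ and $\eps(\eta)>0$, depending also on $n,v,D$, such that $K(\eta)r\leq1$ and $\cE(x,K(\eta)r)\leq\eps(\eta)$ imply the following.
\begin{itemize}
\item[(a)] There are $Y\in\cY$, $y\in Y$, and a distance on $B_{r/\eta}(x)\sqcup B_{r/\eta}(y)$, extending the given ones, for which $d(x,y)$ and the Hausdorff distance of the two balls are less than $\eta r$.
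\item[(b)] Rays $\gamma,\gamma'$ from $x$ of length greater than $2r$ satisfy $\Theta_{\gamma,\gamma'}(s')\leq\Theta_{\gamma,\gamma'}(s)+\eta$ for $r/2\leq s\leq s'\leq2r$.
\end{itemize}
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(M_j,x_j,r_j)$ with $K=j$ and $\eps=j^{-n}$. Rescale so that $r_j=1$. Then $\int_{B_j(x_j)}\sigma\leq j^{-2}$. A subsequence converges to a proper geodesic space $Y$ with a measure satisfying \eqref{ahlfors} at all scales. For fixed $R$ and large $j$, \eqref{segment} and \eqref{ep} give
\[
\int_{B_R(x_j)^3}\cF_p(y,z)\,dp\,dy\,dz
\leq CR^{2n}\int_{B_R(x_j)}\int_{B_{3R}(p)}\sigma\,d_p^{3-n}\,dp
\leq CR^{2n+3}\int_{B_{4R}(x_j)}\sigma\to0.
\]
Hence any four distinct points $y_0,\dots,y_3\in Y$ are limits of quadruples in $M_j$ in which no point lies in the cut locus of another, and for which $\cF$ tends to zero on every ordered triple of distinct points. By Lemma~\ref{comparison}(i) there are $w_1,w_2,w_3\in\R^n$ with
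\[
|w_i|=d(y_0,y_i),\qquad d(y_i,y_l)\leq|w_i-w_l|.
\]
The three comparison angles at $y_0$ are at most the angles between the $w_i$, so their sum is at most $2\pi$. Thus $Y\in\cY$, and (a) holds for large $j$. Along two minimizing geodesics in $Y$ with a common origin the function $\Theta$ is nonincreasing. So (b) holds for large $j$ as well, a contradiction.
\end{proof}

\begin{lemma}\label{modelLLC}
There is $L=L(n,v,D)\geq2$ such that every ball $B_r(y)$ in a space $Y\in\cY$ is contractible in $B_{Lr}(y)$.
\end{lemma}

\begin{proof}
We use two theorems of Perelman, see \cite{Kapovitch}. Every point of a finite dimensional Alexandrov space has arbitrarily small contractible open neighborhoods. If $(Y_j,y_j)\to(Y,y)$ with a common lower curvature bound and without drop of dimension, then for large $j$ there are open embeddings $B_2(y)\to Y_j$ whose images contain $B_1(y_j)$ and which are pointed Gromov--Hausdorff approximations with error tending to zero.

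If the lemma fails, then after scaling there are $Y_j\in\cY$ such that $B_{1/j}(y_j)$ is not contractible in $B_j(y_j)$. Pass to a limit $(Y,y)$ and choose a contractible open set $O$ with $y\in O\subset B_1(y)$. For large $j$ the image of $O$ contains $B_{1/j}(y_j)$ and lies in $B_2(y_j)$. This is a contradiction.
\end{proof}

Given a $1$-Lipschitz function $\rho\colon M\to(0,1]$, let $\td$ be the distance of the continuous metric $\rho^{-2}g$. Integration along curves shows that
\begin{equation}\label{tilde}
\td(x,y)\leq\frac{2d(x,y)}{\rho(x)}\ \text{ if } d(x,y)\leq\frac{\rho(x)}2,\qquad
d(x,y)\leq2\rho(x)\,\td(x,y)\ \text{ if }\td(x,y)\leq1.
\end{equation}
The function $\log\rho$ is $1$-Lipschitz for $\td$. By \eqref{ahlfors}, a $\td$-ball of radius $s\leq1$ therefore contains at most $C(s/\delta)^n$ points that are $\delta$-separated for $\td$, where $\delta\leq s$.

The next proof combines extension over skeleta, as in \cite{Petersen}, with an iteration over scales of the kind used in Reifenberg's disc theorem.

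\begin{proposition}\label{extension}
There are $\eps_0,\delta_0,C_1>0$, depending only on $n,v,D$, with the following property. Suppose that $\cE(x,R)\leq\eps_0$ whenever $R\leq\rho(x)/2$, and let $\delta\leq\delta_0$.
\begin{itemize}
\item[(i)] Let $Z$ be a locally finite simplicial complex of dimension at most $n+1$, and let $Z_0$ be a subcomplex containing all vertices. If $f\colon Z_0\to M$ is continuous and $\diam_{\td}f(\Delta\cap Z_0)\leq\delta$ for every simplex $\Delta$, then $f$ extends to $Z$ with $\diam_{\td}f(\Delta)\leq C_1\delta$.
\item[(ii)] Two continuous maps from a locally finite polyhedron of dimension at most $n$ to $M$ that are $\delta$-close for $\td$ are joined by a homotopy whose tracks have $\td$-diameter at most $C_1\delta$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $\eta$ small in terms of $n$ and $L$. Put $\eps_0=\eps(\eta)$ and $K_0=\max\{K(\eta),3L\}$. We show by induction on $k\in\{0,\dots,n\}$:
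\begin{equation}\label{LC}
\text{if } r\leq\frac{\rho(x)}{2K_0},\text{ then every } f\colon S^k\to B_r(x)\text{ extends to } D^{k+1}\to B_{8Lr}(x).
\end{equation}
The case $k=0$ is clear. Let $k\geq1$, and take $(Y,y)$ from Lemma~\ref{approx}(a). Triangulate $S^k$ finely, move the images of the vertices to nearby points of $Y$, and extend over the skeleta by Lemma~\ref{modelLLC}. We obtain $f'\colon S^k\to B_{2r}(y)$ with $d(f,f')\leq C(n,L)\eta r$. It extends to $F'\colon D^{k+1}\to B_{2Lr}(y)$.

Triangulate $D^{k+1}$ so that the images of simplices under $F'$ and $f$ have diameter at most $\eta r$. Keep $f$ on the boundary, and send each interior vertex to a point of $M$ within $\eta r$ of its image under $F'$. The induction hypothesis extends this map over the $k$-skeleton, with simplex images of diameter at most $C(n,L)\eta r$. For $\eta$ small the image lies in $B_{3Lr}(x)$, and the boundary of each $(k+1)$-simplex is mapped into a ball $B_{r/2}(x')$ with $x'\in B_{3Lr}(x)$. On $B_{3Lr}(x)$ we have $\rho\geq\rho(x)/2$. This justifies the use of the induction hypothesis and gives $r/2\leq\rho(x')/(2K_0)$.

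We can thus repeat the construction in each $(k+1)$-simplex, with $r/2$ in place of $r$. After finitely many rounds the radius is below the injectivity radius of $M$, and we fill by geodesic cones. The image stays within $3Lr\sum_{j\geq0}2^{-j}+r<8Lr$ of $x$. This proves \eqref{LC}.

Part (i) follows from \eqref{LC} and \eqref{tilde} by extension over skeleta. For (ii), triangulate the polyhedron finely, apply (i) to its product with an interval, and adjust the constants.
\end{proof}

\section{Neck decomposition and the Betti number estimate}\label{sec:necks}

We now split $M$ into long annuli and a remainder of controlled size. Decompositions of this type appear in \cite{AC,CN}. Here the number of pieces has to be linear in
\[
m:=1+\int_M\sigma^{n/2}.
\]
Fix $\eta_1>0$ small in terms of $\delta_0$ and $C_1$, as required in Lemma~\ref{push} below. Put
\[
\eps:=\min\{\eps_0,\eps(\eta_1)\},\qquad K:=\max\{100,2K(\eta_1)\}.
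\]
For each $s=2^{-j}$, $j\geq0$, choose a maximal $s$-separated set $X_s\subset M$. A pair $(x,s)$ with $x\in X_s$ is \emph{bad} if $\int_{B_{2s}(x)}\sigma>\eps(s/2)^{n-2}$.

\begin{lemma}\label{bad}
There are at most $C\int_M\sigma^{n/2}$ bad pairs. If $R\leq1$ and $\cE(y,R)>\eps$, then there is a bad pair $(x,s)$ with $R\leq s<2R$ and $d(x,y)\leq s$.
\end{lemma}

\begin{proof}
By \eqref{ahlfors}, for small $c$ the set $\{\sigma\leq cs^{-2}\}$ contributes at most $\frac12\eps(s/2)^{n-2}$ to the integral over $B_{2s}(x)$. For fixed $s$ these balls have bounded overlap. Since $n\geq3$, the number of bad pairs is at most
\[
C\sum_ss^{2-n}\int_{\{\sigma>cs^{-2}\}}\sigma
=C\int_M\sigma\sum_{s^2\sigma>c}s^{2-n}\leq C\int_M\sigma^{n/2}.
\]
For the second claim take the dyadic $s\in[R,2R)$ and $x\in X_s$ with $d(x,y)\leq s$. Then $B_R(y)\subset B_{2s}(x)$.
\end{proof}

Let $P$ consist of $X_1$ and the centers of the bad pairs, so that $|P|\leq Cm$. Since $\sigma$ is bounded, there is $s_0\in(0,1)$, depending on $M$, with $\cE(y,R)\leq\eps$ for all $y$ and all $R\leq s_0$. From now on,
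\[
\rho:=\max\{d(\cdot,P),s_0\}.
\]
By Lemma~\ref{bad}, Proposition~\ref{extension} applies to this function.

Enumerate $P=\{p_1,p_2,\dots\}$ so that each point is as far as possible from the set of its predecessors. Let $\lambda(p_1)=1$, and let $\lambda(p_j)$ be the minimum of $1$ and this distance. For $t\leq1$ the set $P_t:=\{\lambda\geq t\}$ is $t$-separated, and every point of $P$ has distance less than $t$ from $P_t$.

An \emph{event} is a bad pair, or one of the pairs $(p,s_0)$ and $(p,\lambda(p))$ with $p\in P$. There are at most $Cm$ events. A radius $r\in[s_0,\lambda(p)]$ is \emph{quiet} for $p\in P$ if no event $(x,s)$ satisfies
\begin{equation}\label{event}
d(x,p)\leq Kr\quad\text{and}\quad r/K\leq s\leq Kr.
\end{equation}

\begin{lemma}\label{quiet}
Let $r$ be quiet for $p$. Then $Ks_0<r<1/K$ and $\cE(p,K(\eta_1)r)\leq\eps$. Every point of $P$ within $Kr/2$ of $p$ is within $r/K$ of $p$, and
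\begin{equation}\label{rhoneck}
d_p/2\leq\rho\leq d_p\quad\text{on }\{r/4\leq d_p\leq4r\}.
\end{equation}
\end{lemma}

\begin{proof}
The events $(p,s_0)$ and $(p,\lambda(p))$ give $s_0<r/K$ and $Kr<\lambda(p)\leq1$. The bound on $\cE$ follows from Lemma~\ref{bad}. Let $p'\in P$ with $d(p,p')\leq Kr/2$, and choose $p''\in P_{r/K}$ with $d(p',p'')<r/K$. Then $d(p,p'')\leq Kr$, so $\lambda(p'')>Kr$. Distinct points with $\lambda>Kr$ are more than $Kr$ apart. Hence $p''=p$. It follows that $d_p-r/K\leq d(\cdot,P)\leq d_p$ on $\{d_p\leq4r\}$, which gives \eqref{rhoneck}.
\end{proof}

\begin{definition}
An annulus $A(p;a,b):=\{a\leq d_p\leq b\}$ is a \emph{neck} if $p\in P$ and all $r\in[a,b]$ are quiet for $p$. A \emph{neck system} is a finite family of necks for which the annuli $A(p;a/4,4b)$ are pairwise disjoint. Its \emph{size} is the number of necks plus the least number of $\td$-balls of radius one needed to cover the complement of the necks.
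\end{definition}

To \emph{trim} an interval with endpoints $a<b$ means to replace it by $[100a,b/100]$, or to discard it if this set is empty. To \emph{cut} a neck at $k$ radii means to divide $[a,b]$ at these radii and to trim all pieces. By \eqref{ahlfors}, \eqref{tilde} and \eqref{rhoneck}, cutting turns a neck system into a neck system and increases its size by at most $C(k+1)$. Cutting where $V_p$ crosses the multiples of $\tau$, we can make all necks $\tau$-pinched with at most $C/\tau$ cuts per neck.

\begin{proposition}\label{decomposition}
There is a neck system of size at most $Cm$.
\end{proposition}

\begin{proof}
Fix an event $(x,s)$. For given $p$, the radii $r\in[s_0,\lambda(p)]$ satisfying \eqref{event} form a subinterval of $[s/K,Ks]$. If it is nonempty, then $p\in P_{s/K}$ and $d(p,x)\leq K^2s$, which holds for at most $C$ points $p$. So the radii that are not quiet form, for all $p$ together, at most $Cm$ intervals of bounded logarithmic length. Trim the complementary intervals. This gives at most $Cm$ necks.

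Enlarged annuli with the same center are disjoint because of the trimming. Suppose that $y\in A(p;r/4,4r)\cap A(p';r'/4,4r')$, where $p\neq p'$ and $r'\leq r$ are quiet for $p'$ and $p$, respectively. Then $d(p,p')\leq8r$, so $d(p,p')\leq r/K$ by Lemma~\ref{quiet}. This forces $r'\geq r/20$. But $d(p,p')\geq\min\{\lambda(p),\lambda(p')\}\geq r'$, a contradiction.

Now let $y\in M$ and $r=\rho(y)$. There is $p\in P_r$ with $d_p(y)\leq2r$. If $[r,2r]$ lies in a trimmed interval of $p$, then $r=d(y,P)\leq d_p(y)$, and $y$ lies in a neck. Otherwise $r$ is within a factor $200$ of a radius that is not quiet for $p$. The complement of the necks is therefore covered by $Cm$ sets of the form $\{d_p\leq4t,\ t\leq\rho\leq2t\}$. Each of them is covered by $C$ unit balls of $\td$.
\end{proof}

Following Gromov \cite{Gromov}, we estimate ranks of inclusion maps. Homology has coefficients in $\mathbb F$.

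\begin{lemma}\label{rank}
Let $S\subset M$ be open and covered by $k$ unit balls of $\td$. If $S'$ contains the $\td$-neighborhood of $S$ of radius $1/10$, then $H_*(S)\to H_*(S')$ has rank at most $Ck$.
\end{lemma}

\begin{proof}
Fix $\delta$ small in terms of $\delta_0$ and $C_1$, and choose a maximal $\delta$-separated subset of $(S,\td)$. Let $Z$ be the complex whose simplices are its subsets with at most $n+1$ points and diameter at most $3\delta$. It has at most $Ck$ simplices. Triangulate $S$ with simplices of diameter at most $\delta$, and send each vertex to a nearest vertex of $Z$. This defines a simplicial map $S\to Z$. Proposition~\ref{extension}(i) gives a map $Z\to S'$ that is the inclusion on vertices. By part (ii) the composition is homotopic in $S'$ to the inclusion of $S$.
\end{proof}

\begin{lemma}\label{push}
There is $\tau_1=\tau_1(n,v,D)>0$ such that the following holds for every $\tau_1$-pinched neck $A(p;a,b)$ with $b\geq8a$. Each continuous map $f\colon Z\to A(p;a,b)$ from a finite complex of dimension at most $n$ is homotopic in $M$ to a map into $A(p;b/8,b)$.
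\end{lemma}

\begin{proof}
Take $\tau_1$ from Lemma~\ref{rays} with $\beta=\eta_1$. It suffices to show, for $2a\leq r\leq b/4$, that a map $f$ into $A(p;r/2,b)$ is homotopic to a map into $A(p;r,b)$. In this proof $C'$ depends only on $C_1$.

Subdivide $Z$ so that the images of simplices have $\td$-diameter at most $\eta_1$. For a vertex $z$ let $s_z=d_p(f(z))$, and choose a ray $\gamma_z$ with direction in $E(f(z))$. For $t\in[r/2,2r]$ put
\[
H(z,t):=\begin{cases}f(z),&t\leq s_z,\\ \gamma_z(t),&t>s_z.\end{cases}
\]
Let $z,z'$ be adjacent with $s_z\leq s_{z'}$. Then $s_{z'}\leq(1+2\eta_1)s_z$ and $\Theta_{\gamma_z,\gamma_{z'}}(s_{z'})\leq C'\eta_1$. We claim that $\td(H(z,t),H(z',t))\leq C'\eta_1$. For $t\leq s_{z'}$ both points are $C'\eta_1$-close to $f(z)$. For $t>s_{z'}$ the claim follows from Lemma~\ref{approx}(b), which applies by Lemma~\ref{quiet}.

Triangulate $Z\times[r/2,2r]$ using time steps of length at most $\eta_1r$. Let $Z_1$ be the subcomplex spanned by the vertices with $s_z\geq2r$. Set $H=f$ on $Z\times\{r/2\}$ and on $Z_1\times[r/2,2r]$. For $\eta_1$ small, Proposition~\ref{extension}(i) extends $H$ to a homotopy. At time $2r$ it equals $f$ on $Z_1$, and it maps all other simplices $C'\eta_1$-close to $\{d_p=2r\}$. Hence the final image lies in $A(p;r,b)$.
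\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Start from Proposition~\ref{decomposition}, cut to make all necks $\tau_1$-pinched, and discard those with $b<10^3a$. The size is still at most $Cm$. With unions taken over all necks, put
\begin{align*}
W&=\bigcup\{2a<d_p<b/2\},& U&=M\setminus\bigcup A(p;4a,b/4),\\
W'&=\bigcup\{a<d_p<b\},& U'&=M\setminus\bigcup A(p;16a,b/16).
\end{align*}
Then $M=U\cup W$, and $U'$ is covered by $Cm$ unit balls of $\td$. The Mayer--Vietoris boundary map $H_*(M)\to H_{*-1}(U'\cap W')$ factors through $H_{*-1}(U\cap W)$. The set $U'\cap W'$ contains the $1/10$-neighborhood of $U\cap W$, so by Lemma~\ref{rank} this map has rank at most $Cm$. Its kernel is spanned by the images of $H_*(U')$ and $H_*(W')$ in $H_*(M)$. The first image has dimension at most $Cm$ by Lemma~\ref{rank}, and it contains the second by Lemma~\ref{push}.
\end{proof}

\section{Radial tubes and the finiteness theorem}\label{sec:tubes}

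Assume now that $\|\sigma\|_{n/2,1}\leq\Lambda$. In Lemma~\ref{push} we compared rays over a bounded range of scales. The second term in \eqref{lorentz} allows us to compare them along a whole neck.

For a ray $\gamma$ from $p$, define a measure on its radii in $(0,1]$ by
\[
\nu_\gamma(I):=\int_Is^{-n-2}\int_{B_s(p)}\cF_p(\gamma(s),z)\,dz\,ds,
\]
and let $\bar\nu_p(I):=\int\!\int_IJ(s,\theta)\,d\nu_{\gamma_\theta}(s)\,d\theta$. For $t\leq1$, \eqref{segment} and \eqref{ep} give
\[
\bar\nu_p([t/2,t])\leq Ct^{-2n-1}\int_{B_t(p)}\int_{B_t(p)}\cF_p\leq Ct^{-1}\int_{B_{2t}(p)}\sigma\,d_p^{3-n}.
\]
Summing over dyadic $t$ and using \eqref{lorentz}, we obtain
\begin{equation}\label{total}
\bar\nu_p((0,1])\leq C\int_M\sigma\,d_p^{2-n}\leq C\Lambda.
\end{equation}
None of these measures has atoms.

\begin{lemma}\label{frame}
For $0<\beta<1/10$ there is $\tau=\tau(\beta,n,v,D)\in(0,1)$ with the following property. Let $[a,b]$ be $\tau$-pinched at $p$ with $\bar\nu_p([a,b])\leq\tau$. Call a ray $\gamma$ from $p$ \emph{tame} if its length exceeds $b$ and $\nu_\gamma([a,b])\leq\sqrt\tau$.
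\begin{itemize}
\item[(i)] Tame rays satisfy $\Theta_{\gamma,\gamma'}(r')\leq\Theta_{\gamma,\gamma'}(r)+8\beta$ for $a\leq r\leq r'\leq b$.
\item[(ii)] There is a family $\Gamma$ of at most $C\beta^{-n}$ tame rays such that every $y$ with $r=d_p(y)\in[a,b]$ satisfies $d(y,\gamma(r))\leq6\beta r$ for some $\gamma\in\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mu$ and $E(y)$ be as in Lemma~\ref{rays}. For a tame ray $\gamma$ and a ray $\gamma_\theta$ of length greater than $2b$, set
\[
Z_\gamma(\theta):=\frac1\beta\int_{1-\beta}^1\int_a^bs^{-2}\cF_p(\gamma(s),\gamma_\theta(\lambda s))\,ds\,d\lambda.
\]
For $\lambda\in[1-\beta,1]$, the quotient $d(\gamma(s),\gamma_\theta(\lambda s))/s$ differs from $\Theta_{\gamma,\gamma_\theta}(s)$ by at most $\beta$. Integrate Lemma~\ref{comparison}(ii) in $s$ and average in $\lambda$. If $Z_\gamma(\theta)\leq\beta$, this gives
\begin{equation}\label{most}
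\Theta_{\gamma,\gamma_\theta}(r')\leq\Theta_{\gamma,\gamma_\theta}(r)+3\beta\qquad\text{for all }a\leq r\leq r'\leq b.
\end{equation}
Since $J$ is nonincreasing, the map $(\lambda,\theta)\mapsto\gamma_\theta(\lambda s)$ sends $d\lambda\,d\mu$ to a measure bounded by $Cs^{-n}\vol|_{B_s(p)}$. Thus $\int Z_\gamma\,d\mu\leq C\beta^{-1}\nu_\gamma([a,b])$, and \eqref{most} fails only on a set of directions of $\mu$-measure at most $C\beta^{-2}\sqrt\tau$. Likewise $\int\nu_{\gamma_\theta}([a,b])\,d\mu\leq\bar\nu_p([a,b])$, so the rays that are not tame have $\mu$-measure at most $\sqrt\tau$.

By Lemma~\ref{rays} we can therefore choose $\tau$ so small that, given any $C\beta^{-n}$ tame rays, each set $E(y)$ contains the direction of a tame ray that satisfies \eqref{most} for all of them.

For (i), choose such a $\theta\in E(\gamma'(r))$ for the two rays $\gamma,\gamma'$. Then
\[
\Theta_{\gamma,\gamma'}(r')\leq\Theta_{\gamma,\gamma_\theta}(r)+\Theta_{\gamma',\gamma_\theta}(r)+6\beta\leq\Theta_{\gamma,\gamma'}(r)+8\beta.
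\]
For (ii), take a maximal $\beta a$-separated subset of $\{d_p=a\}$. For each of its points $x$ choose a tame ray with direction in $E(x)$, and let $\Gamma$ be the resulting family. Given $y$, choose $\theta\in E(y)$ satisfying \eqref{most} for all $\gamma\in\Gamma$. Some $\gamma\in\Gamma$ has $\Theta_{\gamma,\gamma_\theta}(a)\leq2\beta$. Hence $\Theta_{\gamma,\gamma_\theta}(r)\leq5\beta$ and $d(y,\gamma(r))\leq6\beta r$.
\end{proof}

Put $\delta_k=\kappa^k$ for $k\geq1$, where $\kappa>0$ is small in terms of $\delta_0$ and $C_1$. Let $\cN_0$ be the neck system of Proposition~\ref{decomposition}. By \eqref{lorentz} its size is bounded in terms of $n,v,D,\Lambda$.

\begin{lemma}\label{stages}
There are neck systems $\cN_k$, $k\geq1$, each obtained by cutting all necks of its predecessor, and for every neck $A=A(p;a,b)\in\cN_k$ a family $\Gamma_A$ of rays from $p$ of length greater than $b$, such that:
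\begin{itemize}
\item[(a)] the size of $\cN_k$ and the numbers $|\Gamma_A|$ are bounded in terms of $n,v,D,\Lambda,k$, and $\nu_\gamma([a,b])\leq1$ for $\gamma\in\Gamma_A$;
\item[(b)] every $y\in A$, with $r=d_p(y)$, satisfies $d(y,\gamma(r))\leq\delta_kr$ for some $\gamma\in\Gamma_A$;
\item[(c)] for $\gamma,\gamma'\in\Gamma_A$ the oscillation of $\Theta_{\gamma,\gamma'}$ on $[a,b]$ is at most $\delta_k$;
\item[(d)] if $k\geq2$ and $A\subset A^-\in\cN_{k-1}$, then for every $\gamma\in\Gamma_A$ there is $\gamma^-\in\Gamma_{A^-}$ with $\Theta_{\gamma,\gamma^-}\leq2\delta_{k-1}$ on $[a,b]$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A^-\in\cN_{k-1}$, with $\Gamma_{A^-}=\emptyset$ if $k=1$. Put $\beta=\delta_k/10$, and take $\tau$ from Lemma~\ref{frame}. First cut $A^-$ so that each piece is $\tau$-pinched and has measure at most $\tau$ for $\bar\nu_p$ and for all $\nu_{\gamma^-}$, $\gamma^-\in\Gamma_{A^-}$. By \eqref{total} and by (a) for $k-1$, a bounded number of cuts suffices. On each piece the rays of $\Gamma_{A^-}$ are tame.

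On such a piece choose $\Gamma$ by Lemma~\ref{frame}(ii). Then (b) holds. At the inner radius of the piece, each $\gamma\in\Gamma$ has $\Theta_{\gamma,\gamma^-}\leq\delta_{k-1}$ for some $\gamma^-$, by (b) for $k-1$. Lemma~\ref{frame}(i) then gives (d).

By the same lemma, for $\gamma,\gamma'\in\Gamma$ the function $\Theta_{\gamma,\gamma'}$ exceeds its running minimum by at most $8\beta$. The running minimum is nonincreasing with values in $[0,2]$. Cut again, for all pairs, where it crosses the multiples of $\beta$, and assign $\Gamma$ to each resulting neck. The number of cuts is bounded, and the oscillations are now at most $9\beta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{remetrize}]
All neighborhoods below refer to $\td$, and we use \eqref{tilde} and \eqref{rhoneck} to pass between $d$ and $\td$. The \emph{cores} of level $k$ are the arcs $\gamma([a,b])$ with $\gamma\in\Gamma_A$ and $A=A(p;a,b)\in\cN_k$, together with the points of a maximal $\delta_k$-separated subset, for $\td$, of the complement of the necks of $\cN_k$. Let $\cU_k$ be the family of open $10\delta_k$-neighborhoods of these cores.

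By (a), $|\cU_k|\leq N_k(n,v,D,\Lambda)$. By (b), every point is within $4\delta_k$ of a core, so $\cU_k$ covers $M$. Together with (d) this shows that, for $k\geq2$, each core of level $k$ lies within $8\delta_{k-1}$ of a single core of level $k-1$. Since cutting trims every neck, $\cN_k$ is empty for large $k$, depending on $M$. Hence the mesh of $\cU_k$ tends to zero.

The \emph{star} of $U\in\cU_k$ is the union of the members of $\cU_k$ that meet $U$. We claim that, for $k\geq2$,
\begin{equation}\label{star}
\text{each star of $\cU_k$ lies in a member of $\cU_{k-1}$ and is contractible in it.}
\end{equation}
Write $\delta=\delta_k$. Suppose that two arcs of level $k$ contain points $\gamma(r)$ and $\gamma'(r')$ at $\td$-distance at most $40\delta$. Then $d(\gamma(r),\gamma'(r'))\leq80\delta r$. So the arcs belong to the same neck, and $\Theta_{\gamma,\gamma'}(r)\leq160\delta$. By (c) we have $\Theta_{\gamma,\gamma'}\leq161\delta$ on all of $[a,b]$. Thus each arc lies within $644\delta$ of the other.

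It follows that the star of $U$ lies in the open $700\delta$-neighborhood $O$ of a single core $\alpha$. Indeed, if the core of $U$ is an arc, take it as $\alpha$. If it is a point, take any arc whose member of $\cU_k$ meets $U$, or the point itself if there is none.

If $\alpha=\gamma([a,b])$, define
\[
\pi\colon O\to\alpha,\qquad\pi(y)=\gamma\big(\min\{\max\{d_p(y),a\},b\}\big).
\]
If $\alpha$ is a point, let $\pi$ be the constant map. In either case $\pi$ is continuous and $\td(y,\pi(y))$ is at most an absolute constant times $\delta$. By Proposition~\ref{extension}(ii), for $\kappa$ small the inclusion of $O$ is homotopic to $\pi$ within the $\delta_{k-1}$-neighborhood of $\alpha$. This neighborhood lies in a member of $\cU_{k-1}$, and $\alpha$ is contractible. This proves \eqref{star}.

Let $G_0=M\times M$ and $G_k=\bigcup_{U\in\cU_k}U\times U$. These relations are symmetric, and \eqref{star} gives $G_k\circ G_k\circ G_k\subset G_{k-1}$. The metrization lemma \cite[Lemma~6.12]{Kelley} provides a pseudometric $\hat d$ with
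\[
G_k\subset\{\hat d<2^{-k}\}\subset G_{k-1},\qquad k\geq1.
\]
It is continuous because the $G_k$ are open, and it separates points because the mesh tends to zero. As $M$ is compact, $\hat d$ induces the given topology. The members of $\cU_k$ have $\hat d$-diameter at most $2^{-k}$.

Finally, let $2^{-k-2}<t\leq2^{-k-1}$ with $k\geq2$. The open $\hat d$-ball of radius $t$ about $x$ lies in the star of any member of $\cU_k$ containing $x$. By \eqref{star} it is contractible in a member of $\cU_{k-1}$ containing $x$, hence in the ball of radius $2^{-k+1}<8t$.
\end{proof}

It remains to apply the following extension of the topological part of \cite{GPW}. The distances in it need not be length metrics.

\begin{theorem}[Ferry \cite{Ferry}]\label{ferry}
Let $n\geq4$, and let $\phi\colon[0,t_0)\to[0,\infty)$ be continuous with $\phi(0)=0$ and $\phi(t)\geq t$. Let $\mathcal C$ be a Gromov--Hausdorff precompact class of metric spaces, each homeomorphic to a closed $n$-manifold, in which every ball of radius $t<t_0$ is contractible in the concentric ball of radius $\phi(t)$. Then $\mathcal C$ contains only finitely many homeomorphism types.
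\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main1}]
The spaces $(M,\hat d)$ of Proposition~\ref{remetrize} are connected and uniformly totally bounded. So they form a precompact class, and Theorem~\ref{ferry} applies with $\phi(t)=8t$. For $n\geq5$, a closed topological $n$-manifold carries only finitely many smooth structures up to diffeomorphism \cite{KS}.
\end{proof}

\begin{remark}\label{rem:open}
The proof uses only a bound on the left-hand side of \eqref{lorentz}. A bound on $\int\sigma^{n/2}$ alone does not give \eqref{total}. The cross sections of a long neck may then drift slowly through an unbounded total distance, and our argument does not control the resulting identification of its two ends.
\end{remark}

\appendix
\section{Examples below the critical exponent}\label{app}

Here we prove Proposition~\ref{sharp}. Attaching many projective spaces along a sharp edge is Perelman's idea \cite{Perelman}, and cones with slowly varying cross sections are used in \cite{Perelman,CoN}. We attach at exact conical points, so that the attached pieces can be shrunk at will.

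The \emph{link} of a convex cone in $\R^{n+1}$ is the intersection of its boundary with the unit sphere about the apex. By the Crofton formula, the volume of the link is monotone under inclusion and continuous. Call a convex cone \emph{regular} if it is the cone over a compact convex body, in an affine hyperplane, with smooth positively curved boundary. By the Gauss equation the link of a regular cone has $\Sec>1$.

\begin{lemma}\label{cap}
Let $n\geq4$ be even. There is $\omega=\omega(n)>0$ such that for every regular cone $\mathcal K$ whose link has volume less than $\omega$, the manifold $\mathbb{CP}^{n/2}\setminus\{\mathrm{pt}\}$ has a complete metric with $\Ric\geq0$ that is isometric to $\partial\mathcal K$ outside compact sets.
\end{lemma}

\begin{proof}
The complement of a ball in $\mathbb{CP}^{n/2}$ has a metric with $\Ric>0$ and round, strictly convex boundary, see \cite{Perelman} for $n=4$ and \cite{Burdick} in general. Attach a warped product $dr^2+\psi(r)^2g_{S^{n-1}}$, where $\psi$ is concave, has $\psi''<0$ near the junction, and has a small initial slope $c_1\in(0,1)$. The sum of the two second fundamental forms at the junction is positive. Perelman's gluing lemma \cite{Perelman} therefore smooths the metric near the junction while keeping $\Ric>0$ there. Choosing $\psi$ eventually affine, we obtain a metric with $\Ric\geq0$ whose end is the cone over a round sphere of any prescribed radius less than $c_1$. Let $\omega$ be the volume of the $(n-1)$-sphere of radius $c_1$.

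Choose a base of $\mathcal K$ and deform it, by Minkowski interpolation, to a larger round ball centered at the foot of the perpendicular from the apex. The corresponding cones are regular and contain $\mathcal K$. Scale their links down to the volume of the link of $\mathcal K$, and apply Moser's theorem. We obtain a smooth path of metrics $g_s$, $s\in[0,1]$, on $S^{n-1}$ with $\Sec>1$ and a common volume form. Here $g_0$ is round of radius $c_2<c_1$, and $g_1$ is the link of $\mathcal K$. Fix $\lambda>1$ with $\lambda c_2<c_1$ and $\Ric_{g_s}>(n-2)\lambda^2g_s$ for all $s$.

Let $F\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $\Phi$ be smooth and nonincreasing, equal to $\lambda$ on $(-\infty,0]$ and to $1$ on $[3,\infty)$, with $\Phi'<0$ on $[1,2]$. For large $T$ consider
\[
dr^2+\varphi(r)^2g_{F(T^{-1}\log r)},\qquad\varphi(0)=0,\quad\varphi'(r)=\Phi(T^{-1}\log r).
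\]
Outside $\{T\leq\log r\leq2T\}$ this is a warped product with $\varphi''\leq0$ and $1\leq\varphi'\leq\lambda$, so $\Ric\geq0$. Inside, the shape operator of a level set is $\varphi'/\varphi$ times the identity plus a trace-free term of size $O(1/(Tr))$. For unit vectors $e$ tangent to the level set it follows that
\[
r^2\Ric(\partial_r,\partial_r)\geq\frac cT-\frac C{T^2},\qquad
r^2|\Ric(\partial_r,e)|\leq\frac CT,\qquad
r^2\Ric(e,e)\geq c-\frac CT,
\]
where now $c,C>0$ depend on the choices above but not on $T$. Hence $\Ric\geq0$ for large $T$. For small $r$ this metric is the cone over the round sphere of radius $\lambda c_2$, and for large $r$ it is the end of $\partial\mathcal K$. Replace its tip by a small copy of the manifold from the first paragraph.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sharp}]
Fix $\alpha\in(0,1/2)$ with $\alpha^{n-2}\vol S^{n-1}<\omega$. Choose distinct points $x_1,\dots,x_k$ on the unit circle of $\R^2\times\{0\}\subset\R^{n+1}$. Let $Q$ be the convex hull of these points and $\overline{B_\alpha(0)}$. The tangent cone of $Q$ at $x_j$ contains no line. It lies in the product of the tangent line of the circle with a round cone of half-angle $\arcsin\alpha$, and the link of this product has volume $\alpha^{n-2}\vol S^{n-1}$. Hence there is a regular cone $\mathcal K_j$ with apex $x_j$, with link of volume less than $\omega$, and with $Q\setminus\{x_j\}$ in its interior.

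Write $\mathcal K_j=\{f_j\leq0\}$, where $f_j$ is convex, negative in the interior, and smooth away from the line through $0$ and $x_j$. Take a regularized maximum of $|x|^2-4,f_1,\dots,f_k$ with a sufficiently small parameter. Its zero set $X$ is a convex hypersurface that is smooth away from the $x_j$ and agrees with $\partial\mathcal K_j$ near $x_j$. It encloses $B_{\alpha/2}(0)$ and lies in $\overline{B_2(0)}$. Thus $X$ has $\Sec\geq0$, intrinsic diameter at most $2\pi$, and volume at least $(\alpha/2)^n\vol S^n$.

Replace a neighborhood of each $x_j$ by the manifold of Lemma~\ref{cap}, scaled by a small factor $t$. The result $M_t$ is simply connected and has $\Ric\geq0$ and $b_2=k$. For small $t$ it lies in $\cM(n,v,7)$ with $v=\frac12(\alpha/2)^n\vol S^n$. The function $\sigma$ vanishes outside the attached pieces. Therefore $\|\sigma\|_{n/2,1}$ is independent of $t$, while $\int_{M_t}\sigma^q$ is a constant multiple of $t^{n-2q}$. For $q<n/2$ this tends to zero with $t$.
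\end{proof}

\end{document}
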